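\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{assump}[theo]{Assumption}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{stat}[theo]{Statement}

\newcommand\id{\operatorname{id}}
\newcommand\ran{\operatorname{ran}}
\newcommand\Add{\operatorname{Add}}
\newcommand\Mod{\operatorname{\bf Mod}}
\newcommand\ca{\mathcal{A}}
\newcommand\cc{\mathcal{C}}
\newcommand\ck{\mathcal{K}}
\newcommand\cp{\mathcal{P}}
\newcommand\bp{\mathbb{P}}
\newcommand\bq{\mathbb{Q}}

\begin{document}
\title{Enochs' conjecture below a Woodin cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Enochs' conjecture, which asserts that every covering class of modules is closed under directed colimits, is consistent with ZFC provided that the weak Vop\v{e}nka principle is. Its consistency strength is therefore less than that of a single Woodin cardinal. The result extends to all locally presentable additive categories. The proof combines a tameness theorem for covers with a continuous selection principle obtained by Cohen forcing.
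\end{abstract}

\maketitle

\section{Introduction}
Approximation theory studies arbitrary modules by means of maps from a chosen class $\cc$, and it works best when these maps can be taken minimal, that is, when every module has a $\cc$-cover. Bass \cite{Ba} showed that all modules have projective covers exactly when the projective modules are closed under directed colimits. Enochs \cite{E} proved that one half of this is general: a precovering class closed under directed colimits is covering. The assertion that, conversely, every covering class is closed under directed colimits is known as Enochs' conjecture. It holds for the left-hand class of a cotorsion pair whose right-hand class is closed under directed colimits \cite{AST}. Given enough non-reflecting stationary sets, it also holds for the summands of sums of copies of one module (\cite{S}; see also \cite{CP}) and for the modules filtered by members of a given set \cite{BS}. Recently, however, Zhang \cite{Z} constructed a counterexample from the nonexistence of measurable cardinals, and asked whether the conjecture is refutable in ZFC or independent of it. A model of the conjecture must therefore contain large cardinals, and one would like to know how large they have to be.

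Statements about arbitrary classes of modules are usually approached through Vop\v{e}nka's principle (see \cite{EB} and \cite{Co}). We will show that far less is needed here. The \textit{weak Vop\v{e}nka principle} (WVP) of \cite{ART} says that the opposite of the ordered class of ordinals has no full embedding into the category of graphs. By work of Wilson \cite{W} and of Bagaria and Wilson \cite{BW}, it holds in $V_\delta$ whenever $\delta$ is a Woodin cardinal, which places it well below the supercompact cardinals implied by Vop\v{e}nka's principle. Our main result, Theorem \ref{main}, is that \textit{if $\mathrm{ZFC}+\mathrm{WVP}$ is consistent, then so is $\mathrm{ZFC}$ together with Enochs' conjecture}. Under this hypothesis the conjecture is independent of ZFC, and it implies neither Vop\v{e}nka's principle nor the existence of a Woodin cardinal. The covering class is not assumed to be closed under extensions or to be generated by a set. Since exactness plays no role in the argument, we may also replace modules by any locally presentable additive category, such as the categories of contramodules studied in \cite{PR} and \cite{BP}.

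One step of our proof has a parallel in the treatment of Boney's tameness theorem \cite{Bo} by Lieberman and Rosick\'y (\cite{LR} 5.2). They collect the relevant diagrams into a category of configurations and observe that those which can be completed form a sieve. A large cardinal, acting through the theorem of Makkai and Par\'e on accessible images (\cite{MP} 5.5.1), then puts a large configuration into this sieve once its small parts are there. We consider the sieve of maps into an object $N$ which factor through $\cc$, and show that it contains a map assembled from small covers. As $\cc$ is an arbitrary class, the theorem of Makkai and Par\'e is not available. Its place is taken by a cardinal which is strong for the class of configurations, and by the maps out of products used in \cite{W} and \cite{BW}. The conclusion is a form of tameness: for suitable $N$, the elements of the cover of $N$ are separated by a small number of maps into small covers, and this bounds the size of the cover. With such a bound, Cohen forcing lets us lift endomorphisms of $N$ to the cover continuously, and minimality does the rest.

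We stress that the result is one of relative consistency. We derive the conjecture from WVP together with a combinatorial principle which can be forced, and we do not prove that WVP alone implies it. Nor do we prove any lower bound beyond that of \cite{Z}.

\section{Covering classes}

We work in ZFC. Classes are definable from parameters, so that assertions about all classes, including WVP and Enochs' conjecture, are schemes. The following is in force throughout.

\begin{assump}\label{blanket}
$R$ is a ring and $\ck$ is a full subcategory of the category $\Mod R$ of right $R$-modules, closed under isomorphisms and cocomplete. Colimits are formed in $\ck$, and need not be preserved by the inclusion into $\Mod R$. We write $|N|$ for the cardinality of a module $N$.
\end{assump}

\begin{rem}\label{lp}
Every locally presentable additive category $\ck$ is equivalent to a category of this kind. Let $\ca$ be a small dense subcategory of $\ck$, let $U$ be the coproduct of its objects, and put $R=\ck(U,U)$. The functor $\ck(U,-):\ck\to\Mod R$ is faithful. An $R$-linear map $\ck(U,Y)\to\ck(U,Z)$ commutes with the idempotents belonging to the summands of $U$, and so induces a natural transformation $\ck(-,Y)\to\ck(-,Z)$ on $\ca$, by which it is determined. By density, it comes from a morphism $Y\to Z$. Thus the functor is full.
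\end{rem}

\begin{defi}
Let $\cc$ be a class of objects of $\ck$, closed under isomorphisms. A morphism $p:C\to N$ with $C\in\cc$ is a \textit{precover} if every $f:X\to N$ with $X\in\cc$ has a \textit{lift}, i.e.\ a morphism $u:X\to C$ with $pu=f$. It is a \textit{cover} if, in addition, every $h:C\to C$ with $ph=p$ is an automorphism. The class $\cc$ is \textit{covering} if every object of $\ck$ has a cover.
\end{defi}

We denote by $(E)$ the assertion that, for all $R$ and $\ck$ as in \ref{blanket}, every covering class in $\ck$ is closed under directed colimits. Enochs' conjecture is the case $\ck=\Mod R$. From now on, $\cc$ is a covering class in $\ck$. The first lemma is well known.

\begin{lemma}\label{split}
If the cover $p:C\to N$ is a split epimorphism then $N\in\cc$. In particular, $\cc$ is closed under coproducts.
\end{lemma}
\begin{proof}
If $ps=\id$ then $p(sp)=p$, so $sp$ is an automorphism and $p$ is an isomorphism. If $N$ is a coproduct of objects of $\cc$, lifts of the injections combine to give such an $s$.
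\end{proof}

Lifts are far from unique. Minimality does, however, give a way of singling one out.

\begin{lemma}\label{fixed}
Let $p:C\to N$ be a cover, let $e:N\to N$ factor through an object of $\cc$, and let $\rho:C\to C$ satisfy $p\rho=ep$. If $X\in\cc$ and $f:X\to N$ satisfies $ef=f$, then $f$ has exactly one lift $u$ with $\rho u=u$.
\end{lemma}
\begin{proof}
Since $e$ factors through $\cc$, we have $e=ps$ for some $s:N\to C$. Put $h=\id-\rho+sp$. Then $ph=p-ep+ep=p$, so $h$ is an automorphism and $ph^{-1}=p$. Any lift $u$ of $f$ satisfies
$$
hu=u-\rho u+sf.
$$
Hence a lift $u$ is fixed by $\rho$ if and only if $u=h^{-1}sf$. This morphism is indeed a lift, because $ph^{-1}sf=ef=f$.
\end{proof}

It will be convenient to present directed colimits in a particular way.

\begin{defi}
Let $\theta$ be an infinite regular cardinal. A \textit{chain of projections} of length $\theta$ on an object $X$ is a family $(q_\beta)_{\beta<\theta}$ of endomorphisms of $X$ such that $q_\beta q_\gamma=q_{\min(\beta,\gamma)}$. We put $q_\theta=\id_X$. The \textit{quotient} of the chain is the universal morphism $\pi:X\to L$ in $\ck$ with $\pi q_\beta=0$ for all $\beta<\theta$.
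\end{defi}

\begin{lemma}\label{chains}
Suppose that the quotient of every chain of projections on an object of $\cc$ belongs to $\cc$. Then $\cc$ is closed under directed colimits.
\end{lemma}
\begin{proof}
It suffices to treat colimits of chains (\cite{AR} 1.7). Passing to a cofinal subchain, we consider a chain $(k_{\alpha\beta}:K_\alpha\to K_\beta)_{\alpha\leq\beta<\theta}$ in $\cc$ with $\theta$ infinite and regular. Let $X$ be the coproduct of the $K_\alpha$, with injections $m_\alpha$. By \ref{split}, $X\in\cc$. Define
$$
q_\beta m_\alpha=
\begin{cases}
m_\alpha-m_\beta k_{\alpha\beta} & \text{if }\alpha<\beta,\\
0 & \text{if }\alpha\geq\beta.
\end{cases}
$$
Let $\beta\leq\gamma$. Since $q_\beta$ vanishes on the summands of index at least $\gamma$, we have $q_\beta q_\gamma=q_\beta$. For $\alpha<\beta<\gamma$ we have
$$
q_\gamma q_\beta m_\alpha=(m_\alpha-m_\gamma k_{\alpha\gamma})-(m_\beta-m_\gamma k_{\beta\gamma})k_{\alpha\beta}=q_\beta m_\alpha,
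$$
so $q_\gamma q_\beta=q_\beta$ as well. A morphism out of $X$ annihilates all the $q_\beta$ precisely when its components form a cocone. Thus the quotient is the colimit of the given chain.
\end{proof}

\section{Tree objects}

Fix a chain of projections $(q_\beta)_{\beta<\theta}$ on an object $X\in\cc$, with quotient $\pi:X\to L$. We will prove that $L\in\cc$ by examining the cover of a much larger object, in which many copies of $X$ are glued along a tree. This is a categorical form of the tree modules of \cite{S} and \cite{BS}, which go back to \cite{ES}.

\begin{defi}
Let $\Omega$ be a nonempty set. A family $(f_b:X\to Y)_{b\in\Omega^\theta}$ is \textit{compatible} if $f_bq_\beta=f_{b'}q_\beta$ whenever $\beta<\theta$ and $b|\beta=b'|\beta$. A \textit{tree object} over $\Omega$ is an object $N$ of $\ck$ with a universal compatible family $(\iota_b:X\to N)_{b\in\Omega^\theta}$.
\end{defi}

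Tree objects exist because $\ck$ is cocomplete, and up to isomorphism they depend only on $|\Omega|$. For the rest of this section, $\lambda>\theta$ is a regular cardinal and $N$ is a tree object over $\lambda$. We attach two morphisms to each set $a\subseteq\lambda$.

Fix a partition of $\lambda$ into unbounded sets $Z_\beta$, $\beta<\theta$. For $b\in\lambda^\theta$, let $\ell_a(b)$ be the least $\beta$ such that $b(\beta)\notin a\cap Z_\beta$, and let $\ell_a(b)=\theta$ if there is none. If $b|\beta=b'|\beta$ then
$$
\min(\ell_a(b),\beta)=\min(\ell_a(b'),\beta).
$$
It follows that the families $(q_{\ell_a(b)})_b$ and $(\iota_bq_{\ell_a(b)})_b$ are compatible. So is every family whose members are $\pi$ or $0$. We may therefore define $e_a:N\to N$ and $d_a:N\to L$ by
\begin{equation}\label{ed}
e_a\iota_b=\iota_bq_{\ell_a(b)},
\qquad
d_a\iota_b=
\begin{cases}
\pi & \text{if }\sup\ran b\in a,\\
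0 & \text{otherwise.}
\end{cases}
\end{equation}

By a \textit{path} of length $\beta\leq\theta$ we mean a strictly increasing sequence $t\in\prod_{\gamma<\beta}Z_\gamma$. For such a path we put $\iota_t=\iota_bq_\beta$, where $b\in\lambda^\theta$ is any extension of $t$. This does not depend on the choice of $b$.

\begin{lemma}\label{paths}
{\rm (1)} $e_ae_{a'}=e_{a\cap a'}$ for all $a,a'\subseteq\lambda$.

{\rm (2)} If $t$ is a path with range $B$, then $e_B$ factors through $X$ and $e_B\iota_t=\iota_t$.
\end{lemma}
\begin{proof}
(1) holds because $\ell_{a\cap a'}(b)=\min(\ell_a(b),\ell_{a'}(b))$.

(2) Here $\ell_B(b)$ is the length of the longest common initial segment of $b$ and $t$. Hence $\iota_bq_{\ell_B(b)}=\iota_tq_{\ell_B(b)}$ for every $b$. Thus $e_B=\iota_tr$, where $r:N\to X$ is defined by $r\iota_b=q_{\ell_B(b)}$. If $t$ has length $\beta$ and $b$ extends $t$, then $\ell_B(b)=\beta$ and $e_B\iota_t=\iota_bq_\beta q_\beta=\iota_t$.
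\end{proof}

\section{Tameness}

The definition of a covering class puts no bound on the size of covers. It is to obtain such a bound, and only for this, that we need large cardinals.

Given a class $D$, a cardinal $\kappa$ is called $D$-\textit{strong} if for every $\gamma>\kappa$ there is an elementary embedding $j:V\to M$ into a transitive class, with critical point $\kappa$, such that
\begin{equation}\label{strong}
\gamma<j(\kappa),\qquad V_\gamma\subseteq M,\qquad j(D\cap V_\kappa)\cap V_\gamma=D\cap V_\gamma.
\end{equation}
The following is due to Wilson \cite{W} and, for definable classes, to Bagaria and Wilson \cite{BW}.

\begin{stat}\label{wilson}
WVP holds if and only if for every class $D$ there is a $D$-strong cardinal.
\end{stat}

\begin{rem}\label{mahlo}
Assume WVP. Each nonempty class $D$ then has arbitrarily large $D$-strong cardinals, since a $(\{\beta\}\times D)$-strong cardinal exceeds $\beta$ and is $D$-strong. If $D$ is a closed unbounded class of ordinals, then (\ref{strong}) shows that $D\cap\kappa$ is unbounded in any $D$-strong $\kappa$. So $D$ has arbitrarily large inaccessible members.
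\end{rem}

We isolate the consequence of WVP that we use, in a form which is easy to verify in a forcing extension.

\begin{defi}\label{reflect}
A class $A$ is \textit{total} if for every ordinal $\alpha$ there is $s$ with $(\alpha,s)\in A$. An inaccessible cardinal $\kappa$ \textit{reflects} $A$ if there are a transitive set $M$, an elementary embedding $j:H(\kappa^+)\to M$ with critical point $\kappa$, and a set $s$ such that
$$
(\kappa,s)\in A\cap j(A\cap V_\kappa).
$$
We denote by $(W)$ the assertion that every total class is reflected by arbitrarily large cardinals.
\end{defi}

A cardinal which reflects some class is measurable. Every $A$-strong cardinal $\kappa$ reflects a total class $A$: choose $s$ with $(\kappa,s)\in A$, take $\gamma$ above the rank of this pair, and restrict $j$. Hence WVP implies $(W)$.

A \textit{configuration} at an ordinal $\alpha$ is a tuple $(N,(\iota_b)_b,C,p)$ consisting of a tree object $N$ over the power set $\cp(\alpha)$ and a cover $p:C\to N$. Let $A_\cc$ be the class of pairs $(\alpha,s)$ where $s$ is a configuration at $\alpha$. It is total.

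\begin{theo}\label{tame}
Suppose that $\kappa$ reflects $A_\cc$ and that $R$, $X$ and $\theta$ belong to $V_\kappa$. Let $N$ be a tree object over $\cp(\kappa)$, with cover $p:C\to N$. Then each of $N$ and $C$ is a retract, in $\Mod R$, of a product of at most $\kappa$ modules of cardinality less than $\kappa$. In particular, $|N|\leq 2^\kappa$ and $|C|\leq 2^\kappa$.
\end{theo}
\begin{proof}
Take $j$ and $s$ as in \ref{reflect}. As tree objects and covers are unique up to isomorphism, we may suppose that $s=(N,(\iota_b)_b,C,p)$. Let $I=A_\cc\cap V_\kappa$, and write its elements as
$$
i=(\alpha_i,(N_i,(\iota^i_b)_b,C_i,p_i)).
$$
Then $|I|\leq\kappa$, and $i^*=(\kappa,s)$ belongs to $j(I)$. Form the products $\prod_I C_i$ and $\prod_I N_i$ in $\Mod R$. Their elements lie in $H(\kappa^+)$, and the formula $x\mapsto j(x)(i^*)$ defines maps
$$
k:\prod_{i\in I}C_i\to C,\qquad k':\prod_{i\in I}N_i\to N.
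$$
Since $j$ is elementary and fixes $R$ and its elements, these maps are $R$-linear and satisfy $pk=k'\prod_I p_i$. Thus the map to $N$ assembled from the small covers factors through $\cc$.

For $b\in\cp(\kappa)^\theta$ write $b\cap\alpha$ for the sequence $(b(\beta)\cap\alpha)_{\beta<\theta}$. For each $i\in I$ the family $(\iota^i_{b\cap\alpha_i})_b$ is compatible, so there is $\varphi_i:N\to N_i$ with $\varphi_i\iota_b=\iota^i_{b\cap\alpha_i}$. Let $\varphi:N\to\prod_I N_i$ have components $\varphi_i$. Because $\theta<\kappa$ and $\kappa$ is the critical point, $j(b)\cap\kappa=b$. Also $j(y)=y$ for $y\in X$. Hence
$$
k'\varphi\iota_b(y)=j\bigl(i\mapsto\iota^i_{b\cap\alpha_i}(y)\bigr)(i^*)=\iota_{j(b)\cap\kappa}(j(y))=\iota_b(y).
$$
As $\ck$ is full, $k'\varphi$ is a morphism of $\ck$, and the universal property gives $k'\varphi=\id_N$.

Since $C\in\cc$, each $\varphi_ip:C\to N_i$ has a lift $\psi_i:C\to C_i$. Let $\psi:C\to\prod_I C_i$ have components $\psi_i$. Then
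$$
pk\psi=k'\Bigl(\prod_{i\in I} p_i\Bigr)\psi=k'\varphi p=p,
$$
so $k\psi$ is an automorphism of $C$. This gives the two retractions, and both products have cardinality at most $\kappa^\kappa=2^\kappa$.
\end{proof}

The analogy with tameness of types is that two distinct elements of $C$ are already distinguished in one of the small covers $C_i$. For what follows, the point is that the bound $2^\kappa$ is also the cardinality of the set over which the tree object is built.

\section{Continuous selections}

Let $\lambda$ be an uncountable regular cardinal. We identify $\cp(\lambda)$ with $2^\lambda$, and give $2^\lambda$ and $\lambda^\lambda$ the topology in which a basic open set prescribes fewer than $\lambda$ values. For $c\subseteq\lambda$, let $[c]$ be the subspace of those $a\subseteq\lambda$ which differ from $c$ on a bounded set.

\begin{defi}
The principle $S(\lambda)$ says that if $\Phi\subseteq 2^\lambda\times\lambda^\lambda$ is closed and projects onto $2^\lambda$, then there are $c\subseteq\lambda$ and a continuous map $F:[c]\to\lambda^\lambda$ such that $(a,F(a))\in\Phi$ for all $a\in[c]$.
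\end{defi}

We will see in the next section that this principle has no large cardinal strength.

\begin{theo}\label{select}
Let $\pi:X\to L$ be the quotient of a chain of projections of length $\theta$ on $X\in\cc$, and let $p_L:C_L\to L$ be a cover. Let $\lambda>\theta+|X|$ be regular, and let $p:C\to N$ be a cover of the tree object over $\lambda$. If $S(\lambda)$ holds and $N$, $C$, $L$ and $C_L$ have cardinality at most $\lambda$, then $L\in\cc$.
\end{theo}
\begin{proof}
Let $\Phi$ consist of the pairs $(a,f)$ where $a\subseteq\lambda$ and $f$ is a tuple of $R$-linear maps
$$
e^+,e^-:N\to N,\quad d:N\to L,\quad \rho^+,\rho^-:C\to C,\quad g:C\to C_L
$$
such that $e^+=e_a$, $e^-=e_{\lambda\setminus a}$, $d=d_a$ and
$$
p\rho^+=e^+p,\qquad p\rho^-=e^-p,\qquad p_Lg=dp.
$$
By the assumption on cardinalities we can regard $f$ as an element of $\lambda^\lambda$, with one coordinate for each value of each of the six maps and any remaining coordinates equal to $0$. For linear maps, the conditions $e^+=e_a$, $e^-=e_{\lambda\setminus a}$ and $d=d_a$ can be tested on the elements $\iota_b(y)$, and by (\ref{ed}) each test involves at most $\theta$ coordinates of $a$. So $\Phi$ is defined by a conjunction of conditions, each depending on fewer than $\lambda$ coordinates, and is closed. It projects onto $2^\lambda$ because $C\in\cc$ and $p$, $p_L$ are precovers.

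By $S(\lambda)$ there are $c\subseteq\lambda$ and maps $\rho^+_a$, $\rho^-_a$, $g_a$, depending continuously on $a\in[c]$, such that
$$
p\rho^+_a=e_ap,\qquad p\rho^-_a=e_{\lambda\setminus a}p,\qquad p_Lg_a=d_ap.
$$
For a bounded set $B\subseteq\lambda$ put
$$
\rho_B=\rho^+_{c\cup B}\,\rho^-_{c\setminus B}.
$$
The intersection of $c\cup B$ with the complement of $c\setminus B$ is $B$, so $p\rho_B=e_Bp$ by \ref{paths}(1). If $B$ is the range of a path $t$, then \ref{paths}(2) and \ref{fixed} show that $\iota_t$ has exactly one lift fixed by $\rho_B$.

We construct a path $\eta$ of length $\theta$ by recursion. Suppose that $\beta<\theta$ and that the path $\eta|\beta$ has been defined, with range $B_\beta$. Let $w_\beta:X\to C$ be the lift of $\iota_{\eta|\beta}$ fixed by $\rho_{B_\beta}$. The sets $w_\beta(X)$ and $\rho^-_{c\setminus B_\beta}w_\beta(X)$ have fewer than $\lambda$ elements. By continuity there is $\alpha_\beta<\lambda$, with $B_\beta\subseteq\alpha_\beta$, such that
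\begin{equation}\label{cont}
\rho^+_a\rho^-_{a'}w_\beta=w_\beta\qquad\text{and}\qquad g_aw_\beta=g_{c\cup B_\beta}w_\beta
\end{equation}
whenever $a,a'\in[c]$ agree below $\alpha_\beta$ with $c\cup B_\beta$ and $c\setminus B_\beta$, respectively. Choose $\eta(\beta)\in Z_\beta$ with $\eta(\beta)\geq\alpha_\beta$.

Let $B$ be the range of $\eta$ and $\delta=\sup B<\lambda$. For every $\beta<\theta$ we have $\alpha_\beta<\delta$ and $B\cap\alpha_\beta=B_\beta$. Hence $\rho_Bw_\beta=w_\beta$ by (\ref{cont}). Let $u$ be the lift of $\iota_\eta$ fixed by $\rho_B$. Both $uq_\beta$ and $w_\beta$ are fixed by $\rho_B$, and both are lifts of $\iota_\eta q_\beta=\iota_{\eta|\beta}$, a morphism fixed by $e_B$. The uniqueness in \ref{fixed} yields
$$
uq_\beta=w_\beta\qquad\text{for all }\beta<\theta.
$$

Now put $a_1=(c\cup B)\cup\{\delta\}$ and $a_0=(c\cup B)\setminus\{\delta\}$, and consider
$$
v=(g_{a_1}-g_{a_0})u:X\to C_L.
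$$
Both $a_0$ and $a_1$ agree with $c\cup B_\beta$ below $\alpha_\beta$. So (\ref{cont}) gives
$$
vq_\beta=g_{a_1}w_\beta-g_{a_0}w_\beta=0
$$
for all $\beta<\theta$, and $v=s\pi$ for some $s:L\to C_L$. On the other hand, by (\ref{ed}),
$$
p_Ls\pi=(d_{a_1}-d_{a_0})pu=(d_{a_1}-d_{a_0})\iota_\eta=\pi.
$$
Since $\pi$ is an epimorphism of $\ck$, we get $p_Ls=\id_L$. Thus $L\in\cc$ by \ref{split}.
\end{proof}

The last step, in which two solutions that agree below $\delta$ are subtracted, is familiar from applications of the weak diamond of Devlin and Shelah \cite{DS}. What makes it available is Lemma \ref{fixed}, which lets us determine $uq_\beta$ before the rest of the path has been chosen.

\begin{coro}\label{implication}
Assume $(W)$, or in particular {\rm WVP}. Suppose that $2^\kappa=\kappa^+$ and $S(\kappa^+)$ hold for every measurable cardinal $\kappa$. Then $(E)$ holds.
\end{coro}
\begin{proof}
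Let $\cc$ be a covering class, and let $L$ be the quotient of a chain of projections of length $\theta$ on $X\in\cc$, with cover $C_L\to L$. Choose $\kappa$ reflecting $A_\cc$ such that $R,X,\theta,L,C_L\in V_\kappa$. Then $\kappa$ is measurable. For $\lambda=\kappa^+=2^\kappa$, the tree objects over $\lambda$ and over $\cp(\kappa)$ are isomorphic. By \ref{tame}, the hypotheses of \ref{select} are satisfied, and so $L\in\cc$. Now apply \ref{chains}.
\end{proof}

\section{Consistency}

It remains to produce a model for the hypotheses of \ref{implication}.

\begin{theo}\label{main}
If $\mathrm{ZFC}+\mathrm{WVP}$ is consistent, then so is $\mathrm{ZFC}+(E)$. In particular, it is then consistent that every covering class of modules, and every covering class in a locally presentable additive category, is closed under directed colimits.
\end{theo}

The proof uses two lemmas, each an adaptation of a standard forcing argument. The first is close to the proof that $\mathbf{\Delta}^1_1$ subsets of $2^\lambda$ have the Baire property in Cohen extensions (see \cite{FHK}). The second is the usual way of lifting an extender embedding (see \cite{Cu} and \cite{H}). We write $\Add(\lambda,\mu)$ for the poset of partial functions $\mu\times\lambda\to 2$ of cardinality less than $\lambda$.

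\begin{lemma}\label{cohen}
If $\lambda=\lambda^{<\lambda}$ is uncountable, then $\Add(\lambda,\lambda^+)$ forces $S(\lambda)$.
\end{lemma}
\begin{proof}
The forcing is ${<}\lambda$-closed and has the $\lambda^+$-chain condition. In the extension, let $\Phi$ be a closed set projecting onto $2^\lambda$. It is the set of branches of the tree
$$
T=\{(a|\alpha,f|\alpha):(a,f)\in\Phi,\ \alpha<\lambda\}.
$$
This tree is a subset of a ground model set of cardinality $\lambda$, so it belongs to the extension $V'$ by some bounded set of coordinates. The final model is $V'[G]$, where $G$ is again $\Add(\lambda,\lambda^+)$-generic over $V'$. By weak homogeneity, every condition forces over $V'$ that the branches of $T$ project onto $2^\lambda$. Let $\dot c$ name the first Cohen set. There is then a name $\dot f$ such that every condition forces $(\dot c,\dot f)$ to be a branch of $T$.

Put $c=\dot c^G$. For $a\in[c]$, let $G_a$ be obtained from $G$ by changing the first Cohen set to $a$. The symmetric difference of $a$ and $c$ is bounded, hence lies in $V'$, and $G_a$ is the image of $G$ under an automorphism belonging to $V'$. So $G_a$ is generic over $V'$ and $V'[G_a]=V'[G]$. Define $F(a)=\dot f^{G_a}$. Then $(a,F(a))\in\Phi$.

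Given $a\in[c]$ and $\alpha<\lambda$, some condition in $G_a$ decides $\dot f|\alpha$. This condition mentions the first Cohen set only below some $\beta<\lambda$, and so it belongs to $G_{a'}$ whenever $a'\in[c]$ agrees with $a$ below $\beta$. Thus $F$ is continuous.
\end{proof}

Assume WVP. Let $\bp$ be the Easton support iteration of class length which forces with
$$
\Add(\alpha^+,1)*\Add(\alpha^+,\alpha^{++})
$$
at each inaccessible stage $\alpha$ and is trivial elsewhere. Each factor is computed in the model over which it is used. Let $G$ be generic for $\bp$, and let $\bp_\gamma$ and $G_\gamma$ be the parts below stage $\gamma$. We recall the standard properties of such iterations (see \cite{Cu} and \cite{F}).

\begin{stat}\label{easton}
The forcing relation for each formula is definable, and $V[G]$ satisfies ZFC. For $\gamma$ inaccessible, we may take $\bp_\gamma=\bp\cap V_\gamma$. The part of the iteration from stage $\gamma$ on is ${\leq}\gamma$-closed in $V[G_\gamma]$, and the part after stage $\gamma$ is ${\leq}\gamma^+$-closed in $V[G_{\gamma+1}]$. Mahlo cardinals of $V$ remain inaccessible in $V[G]$.
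\end{stat}

\begin{lemma}\label{lift}
$V[G]$ satisfies $(W)$.
\end{lemma}
\begin{proof}
Let $A$ be a total class of $V[G]$, defined by a formula $\chi(x,z)$ with parameter $z=\dot z^G$. We may assume that every condition forces $\chi(x,\dot z)$ to define a total class, by letting the formula define the universe otherwise. In $V$, put
$$
D=\{(r,\tau): r\in\bp,\ \tau\text{ is a name, and } r\Vdash\chi(\tau,\dot z)\}.
$$
By \ref{mahlo}, it is enough to show that every $D$-strong cardinal $\kappa$ reflects $A$ in $V[G]$. Such a $\kappa$ is Mahlo in $V$, hence inaccessible in $V[G]$.

For every $r\in\bp$ there is $(r',\tau)\in D$ such that $r'\leq r$ and $r'$ forces $\tau$ to be a pair with first entry $\kappa$. The ordinals $\gamma$ such that every $r\in\bp\cap V_\gamma$ has a witness $(r',\tau)\in V_\gamma$ contain a closed unbounded class. By \ref{mahlo}, we can fix an inaccessible $\gamma>\kappa$ with this property. By the genericity of $G_\gamma$, there is
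$$
(r,\tau)\in D\cap V_\gamma\quad\text{with}\quad r\in G_\gamma\quad\text{and}\quad\tau^{G_\gamma}=(\kappa,s)\in A
$$
for some $s$.

Take $j:V\to M$ satisfying (\ref{strong}) for this $\gamma$. The sets $j(f)(\gamma,x)$, where $f$ is a function on $V_\kappa$ and $x\in V_\gamma$, form an elementary submodel of $M$. It contains the range of $j$ and $V_\gamma\cup\{\gamma\}$. Collapsing it preserves (\ref{strong}), so we may assume that every element of $M$ has this form. Since $V_\gamma$ is closed under $\kappa$-sequences, so is $M$. Every $\kappa$-sequence of ordinals in $V[G_\gamma]$ lies in $V[G_\kappa]$ and has a $\bp_\kappa$-name which belongs to $M$. It follows that $M[G_\gamma]$ is closed under $\kappa$-sequences in $V[G_\gamma]$.

Since $V_\gamma\subseteq M$ and $\gamma<j(\kappa)$, the iteration $j(\bp_\kappa)$ factors in $M$ as $\bp_\gamma*\dot\bq$. The poset $\bq$ is ${\leq}\gamma$-closed in $M[G_\gamma]$, and hence ${\leq}\kappa$-closed in $V[G_\gamma]$. Every dense open subset of $\bq$ in $M[G_\gamma]$ has the form $(j(f)(\gamma,x))^{G_\gamma}$, with $f:V_\kappa\to V_{\kappa+1}$ in $V$ and $x\in V_\gamma$. For fixed $f$, the dense open sets of this form make up a family in $M[G_\gamma]$ of cardinality at most $\gamma$ there, so their intersection $O_f$ is dense. In $V[G_\gamma]$ there are only $\kappa^+$ such functions $f$, because $\Add(\kappa^+,1)$ forces $2^\kappa=\kappa^+$. We can therefore construct in $V[G_\gamma]$ a descending sequence of length $\kappa^+$ in $\bq$ which meets every $O_f$. It generates a filter $H$ generic over $M[G_\gamma]$.

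As $j$ fixes $\bp_\kappa$ pointwise, it extends to an elementary embedding
$$
j:V[G_\kappa]\to M[G_\gamma*H],\qquad j(G_\kappa)=G_\gamma*H.
$$
By \ref{easton}, the models $V[G_\kappa]$ and $V[G]$ have the same $H(\kappa^+)$, and the restriction of $j$ to this set belongs to $V[G]$. The set
$$
A_0=\{\sigma^{G_\kappa}:(r',\sigma)\in D\cap V_\kappa\text{ for some }r'\in G_\kappa\}
$$
is contained in $A\cap V_\kappa^{V[G]}$. By (\ref{strong}) we have $(r,\tau)\in j(D\cap V_\kappa)$, and $r\in j(G_\kappa)$. Hence
$$
(\kappa,s)=\tau^{j(G_\kappa)}\in j(A_0)\subseteq j\bigl(A\cap V_\kappa^{V[G]}\bigr).
$$
Thus $\kappa$ reflects $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We check the hypotheses of \ref{implication} in $V[G]$. Lemma \ref{lift} gives $(W)$. Let $\kappa$ be measurable in $V[G]$. It is inaccessible in $V$, so stage $\kappa$ of the iteration is nontrivial. Put $\lambda=\kappa^+$. The first factor at this stage forces $2^\kappa=\lambda=\lambda^{<\lambda}$. By \ref{cohen}, both $2^\kappa=\lambda$ and $S(\lambda)$ hold in $V[G_{\kappa+1}]$. The rest of the iteration adds no $\lambda$-sequences. It therefore adds no points of $2^\lambda\times\lambda^\lambda$ and, closed sets being given by trees of cardinality at most $\lambda$, no closed subsets. So both statements remain true in $V[G]$. Hence $V[G]$ satisfies $(E)$, and the last assertion follows from \ref{lp}.
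\end{proof}

\begin{coro}
Assume that $\mathrm{ZFC}+\mathrm{WVP}$ is consistent. Then Enochs' conjecture is independent of $\mathrm{ZFC}$. It does not imply the existence of a Woodin cardinal, and hence implies neither the existence of a supercompact cardinal nor Vop\v{e}nka's principle.
\end{coro}
\begin{proof}
The conjecture is consistent by \ref{main}, and it fails under $V=L$ by \cite{Z}. If $\delta$ is Woodin, then $V_\delta$ satisfies $\mathrm{ZFC}+\mathrm{WVP}$ by \ref{wilson} and \cite{K} 26.14. If $\mathrm{ZFC}+(E)$ proved that such a $\delta$ exists, it would prove its own consistency by \ref{main}, contrary to G\"odel's second incompleteness theorem. Finally, Vop\v{e}nka's principle yields a supercompact cardinal, and supercompact cardinals are Woodin (see \cite{K}).
\end{proof}

\begin{rem}
In any locally presentable category, a precovering class closed under directed colimits is covering (\cite{PR}; see also \cite{BP} 4.4). In $V[G]$, therefore, the covering classes of a locally presentable additive category are exactly the precovering classes closed under directed colimits. We leave open whether the assumptions on $\kappa^+$ can be removed from \ref{implication}, that is, whether WVP implies Enochs' conjecture outright.
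\end{rem}

\end{document}
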